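# Fast Sampling Operators for Compressed Sensing: When Is Linear Time Possible?

Claude

*Autonomous unpublished manuscript*

**Abstract**

An iteration of a thresholding algorithm costs as much as one application of the $M\times N$ sampling operator and its adjoint. The standard fast restricted isometries need order $N\log M$ operations. We ask whether order $N$ is possible and prove the following.

- Restricted isometries and Johnson–Lindenstrauss transforms with the optimal number of rows can be applied in $O(N)$ operations whenever $M$ is polylogarithmic in $N$.
- In a larger range, $O(N\log\log M)$ operations suffice.
- When the sparsity is proportional to $N$, every restricted isometry with $M\le N/2$ needs $\Omega(N\log\log N)$ operations with bounded coefficients.
- The same lower bound holds for the *unitary* Fourier transform, even with constant error. Morgenstern's classical argument gives no superlinear bound for this matrix.
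- For arbitrary coefficients and sparsity $s$, the operation count times the amplification of rounding errors is $\Omega(N\log^2 s)$.

## I. Introduction

Compressed sensing estimates a nearly $s$-sparse signal $\mathbf y\in\mathbb R^N$ from $M$ observations $\mathbf x=\Phi\mathbf y+\mathbf e$. Blumensath and Davies [1] showed that iterative hard thresholding does this with near-optimal error whenever $\Phi$ is a restricted isometry. Their algorithm spends almost all of its time applying $\Phi$ and $\Phi^*$, and they note that structured operators may cost $O(N\log M)$ or even $O(N)$. This leaves a basic question. Can an operator that cheap satisfy the hypothesis of their theorem?

Subsampled Fourier matrices are restricted isometries with nearly the optimal number of rows [2], [3], [4]. The closely related fast Johnson–Lindenstrauss transforms were introduced by Ailon and Chazelle [5]. For $M\le N^{1/2-\gamma}$, Ailon and Liberty [6] obtained the optimal number of rows at cost $O(N\log M)$; see also [7], [8]. This has remained the benchmark.

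Less is known about lower bounds. Restricted isometries cannot be very sparse [9], but a dense matrix may still be fast. Morgenstern [10] proved that the unnormalised Fourier transform needs order $N\log N$ operations with bounded coefficients. His proof measures the growth of determinants, so it says nothing about an operator that preserves norms. Ailon [11], [12] drew attention to this gap and obtained bounds for the unitary transform by restricting the intermediate stages of the computation.

We make progress from both sides. We construct operators that are faster than $N\log M$, and we prove a superlinear lower bound in Morgenstern's model with no restriction on the intermediate stages.

*A. Paper Overview*

Section II fixes the model. Section III states the main results and derives the lower bound. Section IV derives the upper bound. Section V relates speed to rounding errors. Sections VI and VII compare the results with earlier work and explain their limits.

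*B. Notation*

We write $\|\cdot\|_2$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. The columns of $\Phi$ are $\Phi_i$, and $\Phi_\Gamma$ is the submatrix with columns in $\Gamma$. The letters $C$ and $c_0$ denote positive absolute constants, and $C$ may change from line to line.

## II. Sampling Operators and Linear Circuits

### A. The Restricted Isometry Property

The constant $\delta_s$ of $\Phi$ is the least $\delta$ such that $\big|\|\Phi\mathbf y\|_2^2-\|\mathbf y\|_2^2\big|\le\delta\|\mathbf y\|_2^2$ for all $s$-sparse $\mathbf y$. A random matrix is an *$(\epsilon,\eta)$-embedding* if, for each fixed real $\mathbf y$, this inequality holds with $\delta=\epsilon$ with probability at least $1-\eta$. We use three known facts, for $0<\epsilon,\eta,\delta<1/2$.

1. If a real matrix has $\delta_k\le\epsilon/4$ for some $k\ge C\log(1/\eta)$, then giving its columns independent random signs yields an $(\epsilon,\eta)$-embedding [13].
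2. The Walsh–Hadamard matrix of order $n$ has a selection of at most $C\delta^{-2}k\log^4n$ rows which, after rescaling, has $\delta_k\le\delta$ [2], [14, Ch. 12].
3. A normalised random sign matrix with at least $C\epsilon^{-2}\log(1/\eta)$ rows is an $(\epsilon,\eta)$-embedding [14, Ch. 9].

### B. Linear Circuits

A *circuit* is a directed acyclic graph whose wires carry complex coefficients. Inputs have no incoming wires and outputs have no outgoing wires. Every node other than an input computes the weighted sum of its predecessors. The *size* $\mathcal L$ is the number of nodes.

Each node has at most two incoming and two outgoing wires. Larger degrees are simulated by binary trees, so $\mathcal L$ is, up to a constant, $N+M$ plus the usual operation count. Reversing the wires and conjugating the coefficients gives a circuit of size $O(\mathcal L)$ for the adjoint. A circuit is *$c$-bounded*, where $c\ge1$, if all its coefficients have modulus at most $c$.

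## III. The Cost of a Sampling Operator

### A. Digest: The Main Results

Put

$$\tau(M,N)=\min\left\{1+\frac{\log M}{\log\log N},\ \ \log\log M+\frac{\log M}{\exp(c_0\sqrt{\log\log N})}\right\}. \tag{1}$$

*Theorem 1:* Fix $\gamma>0$. Let $0<\epsilon,\eta<1/2$ and suppose that $M=\lceil C\epsilon^{-2}\log(1/\eta)\rceil\le N^{1/2-\gamma}$. There is a real $M\times N$ $(\epsilon,\eta)$-embedding, every realisation of which has a $C$-bounded circuit of size $O_\gamma(N\tau(M,N))$.

*Corollary 1:* Let $0<\delta<1$ and $M=\lceil C\delta^{-2}s\log(eN/s)\rceil\le N^{1/2-\gamma}$. There is a real $M\times N$ matrix with $\delta_s\le\delta$ such that $\Phi$ and $\Phi^*$ can be applied in $O_\gamma(N\tau(M,N))$ operations.

In the other direction, bounded circuits of linear size can only compute contractions that are nearly sparse.

*Theorem 2:* Suppose that $\|\Phi\|_2\le1$ and that $\Phi$ has a $c$-bounded circuit of size $\mathcal L$. For each $0<t\le\mathcal L$ there is a matrix $S$ with $\|\Phi-S\|_F^2\le t$ that has at most

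$$\exp\exp\big(C\log(2c)\,\mathcal L/t\big) \tag{2}$$

non-zero entries in each row and column.

*Corollary 2:* Let $\Phi$ have a $c$-bounded circuit of size $\mathcal L$.

(a) If $M\le N/2$, $s\ge3$ and $\delta_s\le1/5$, then

$$\mathcal L\ \ge\ \frac{N\log\log s}{C\|\Phi\|_2^2\log(2c)}\ \ge\ \frac{s\log\log s}{3C\log(2c)}. \tag{3}$$

(b) If $\|\Phi-F\|_2\le1/2$, where $F$ is unitary with entries of modulus $N^{-1/2}$, then $\mathcal L\ge N\log\log N/(C\log(2c))$.

### B. Discussion of the Main Results

A matrix with $\delta_{3s}<1/15$ satisfies, after rescaling, the hypothesis of [1, Theorem 1]. Selecting the $s$ largest entries of a vector takes linear time. Hence, for $s\le(\log N)^K$ with $K$ fixed, iterative hard thresholding achieves its uniform error guarantee with $O(s\log(N/s))$ observations and $O(N)$ operations per iteration. For $s$ proportional to $N$ and $M\le N/2$, Corollary 2 rules this out for every operator implemented with bounded coefficients.

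Both results concern cancellation. The fast circuits carry large sums of unrelated quantities along shared wires and separate them only at the end. With bounded coefficients and linear size, this amplification is possible in only a small fraction of all directions. That is enough when $M\ll N$, but not when the operator has order $N$ significant singular values.

### C. Derivation of the Lower Bound

Order the nodes so that wires go forward, with the inputs first and the outputs last. Let $W_{wv}$ be the coefficient of the wire $v\to w$, and put $D=I-W$. Then $D$ is unit triangular and $\|D\|_2\le\Delta:=3c$. Let $J$ insert the inputs and let $O$ read off the outputs. Define

$$A=D^{-1}J,\qquad B=OD^{-1},\qquad\text{so that}\qquad\Phi=OD^{-1}J=BDA. \tag{4}$$

Row $a_v$ of $A$ is the linear form computed at $v$. Column $b_v$ of $B$ is the response of the outputs to a perturbation at $v$. Distances between nodes are measured in the undirected graph, where a ball of radius $\rho$ has at most $5^\rho$ nodes.

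*Lemma 1:* For $R>1$, each of $A$ and $B$ has at most $\mathcal L\log(2c)/\log R$ singular values larger than $R$.

*Proof:* Let $A_j$ consist of the first $j$ rows of $A$, so that $A_N=I$. For $j\ge N$, the next row is $k^*A_j$ with $\|k\|_2^2\le2c^2$. Appending it multiplies $\det(A_j^*A_j)$ by

$$1+k^*A_j(A_j^*A_j)^{-1}A_j^*k\le1+2c^2\le(2c)^2.$$

Thus $\det(A^*A)\le(2c)^{2\mathcal L}$. All singular values of $A$ are at least one, which gives the claim. For $B$, append columns in reverse order, starting from the outputs. ∎

*Proof of Theorem 2:* Put $\kappa=t/100$, $R=(2c)^{\mathcal L/\kappa}$ and $r=\lceil R^8\rceil$. Note that $R\ge\Delta$ and $N/R^2\le\kappa$. We replace $D^{-1}$ by $r$ steps of the Landweber iteration:

$$X=\Delta^{-2}\sum_{j=0}^{r-1}(I-\Delta^{-2}D^*D)^jD^*,\qquad S_0=OXJ.$$

Then $\|S_0\|_2\le r$, and $S_0$ connects only inputs and outputs at distance at most $2r$. The matrix

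$$Y=D-DXD=D(I-\Delta^{-2}D^*D)^r$$

has norm at most $\Delta\max_{0\le x\le1}x(1-x^2)^r\le\Delta/\sqrt r\le R^{-3}$. By (4), $\Phi-S_0=BYA$.

By Lemma 1, each of $A$ and $B$ is the sum of a matrix of norm at most $R$ and a matrix of rank at most $\kappa$. Therefore

$$\Phi=S_0+E+Z,\qquad\|E\|_2\le1/R,\qquad\operatorname{rank}Z\le2\kappa. \tag{5}$$

The term $Z$ may have large norm, and we now remove its effect. Since $\|\Phi-E\|_2\le2$, the matrix $S_0$ has at most $2\kappa$ singular values above $2$. Lower these to $2$ and call the result $S_1$. Then $\Phi-E-S_1$ has rank at most $4\kappa$ and norm at most $4$. Its Frobenius norm is therefore at most $8\sqrt\kappa$.

The function $\max(-2,\min(x,2))$ is odd and 1-Lipschitz. By Jackson's theorem, an odd polynomial $\sum_j\alpha_jx^{2j+1}$ of degree at most $CrR$ approximates it within $1/R$ on $[-r,r]$. Put $S=\sum_j\alpha_jS_0(S_0^*S_0)^j$. Then $\|S-S_1\|_2\le1/R$, and

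$$\|\Phi-S\|_F\le8\sqrt\kappa+2\sqrt N/R\le10\sqrt\kappa=\sqrt t.$$

Finally, $S$ connects only nodes at distance at most $Cr^2R\le CR^{17}$. The bound on the size of balls gives (2). ∎

*Proof of Corollary 2:* (a) Any $s$ entries in one row of $\Phi$ have squared moduli summing to at most $6/5$, while $\|\Phi\|_F^2\ge4N/5$. So a matrix with at most $s$ non-zero entries per row has squared Frobenius distance at least $N/5$ from $\Phi$. Put $\Lambda=\|\Phi\|_2^2\ge\|\Phi\|_F^2/M>1$. Apply Theorem 2 to $\Phi/\sqrt\Lambda$ with $t=N/(6\Lambda)$. The quantity (2) must exceed $s$, which is the first inequality. Splitting the columns into groups of at most $s$ gives $\Lambda\le\frac65\lceil N/s\rceil\le3N/s$, which is the second.

(b) Apply Theorem 2 to $\frac23\Phi$ with $t=N/25$. Then $\|F-\frac32S\|_F\le0.8\sqrt N$, so $S$ has at least $0.36N^2$ non-zero entries. Hence (2) is at least $0.36N$. ∎

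## IV. Derivation of the Upper Bound

It suffices to reduce the dimension by a factor $\log N$, since a Hadamard transform then costs only $O(N)$. We do this with a matrix of small coherence, whose adjoint is built from a network that sends each input to many distant outputs. Throughout, $N$ is large in terms of $\gamma$.

### A. From Networks to Matrices

Let $p$ be an odd prime. A *$(p,g)$-network* is a circuit with $n$ outputs whose nodes $v$ carry symmetric labels $Z_v\in\mathbb F_p^{\nu\times\nu}$, such that:

- each output equals one of the inputs times a constant of modulus one;
- two outputs that repeat the same input satisfy $\operatorname{rank}(Z_v-Z_{v'})\ge g$;
- the inputs have label zero and the size is $O(n\log p)$;
- the *length* $\sum_{v\to w}\operatorname{rank}(Z_w-Z_v)$ is $O(n)$.

The network is *admissible* if it has at most $n/\log N$ inputs and each of $\log n$, $\nu$, $\log p$ and $g$ is at most $(\log N)^{1/3}$.

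*Lemma 2:* Suppose that an admissible $(p,g)$-network exists and that $2\le M\le N^{1/2-\gamma}$. Then there is a real matrix $\Psi$ with $O(N/\log N)$ rows and $N$ unit columns, whose pairwise inner products are at most $1/M$ in modulus. It has a circuit of size $O\big(N(\log p+g^{-1}\log M)\big)$.

*Proof:* Let $q$ be the least power of $p$ with $q^{g/2}\ge M$, and regard the labels as matrices over $\mathbb F_q$. We first arrange that their dimension $d$ satisfies $nq^d\le N$.

If $\log q\le\sqrt{\log N}$, this already holds with $d=\nu$. Otherwise $q>2gn^2$. For a symmetric $Z$ of rank at least $g$, diagonalising $Z$ shows that $\det(G^TZG)$ is a non-zero polynomial of degree $2g$ in the entries of $G\in\mathbb F_q^{\nu\times g}$. By the Schwartz–Zippel lemma, one $G$ makes this determinant non-zero for all the at most $n^2$ relevant differences of output labels. Replace every label by $G^TZ_vG$. The length does not increase, $d=g$, and $nq^g\le np^gM^2\le N$.

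Let $\psi$ be a non-trivial additive character of $\mathbb F_q$, and let $F$ be the unitary Fourier transform on $\mathbb F_q^d$. Define the unitary operators

$$U(Z)=F^{-1}\operatorname{diag}\big(\psi(\xi^TZ\xi)\big)_{\xi\in\mathbb F_q^d}\,F.$$

They satisfy $U(Z+Z')=U(Z)U(Z')$. Their entries are normalised quadratic Gauss sums, of modulus at most $q^{-\operatorname{rank}(Z)/2}$. The multiplier is constant on cosets of $\ker Z$, so $U(Z)$ is a convolution whose kernel is supported on the range of $Z$. Fast Fourier transforms on the cosets of that range apply it in $O(q^d\operatorname{rank}(Z)\log q)$ operations.

Now run the network on vectors in $\mathbb C^{q^d}$, applying $U(Z_w-Z_v)$ along each wire $v\to w$. By induction, node $v$ holds $U(Z_v)$ times its original linear combination of the inputs. Thus an output $v$ holds $U(Z_v)$ times a single input, up to a phase. The total cost is $O(nq^d\log q)$.

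The matrix computed in this way has $nq^d$ unit rows. Two rows are orthogonal if they belong to the same output, or to outputs repeating different inputs. Every other inner product is, up to a phase, an entry of some $U(Z_v-Z_{v'})$, and so has modulus at most $q^{-g/2}\le1/M$.

Take the adjoint, form the direct sum of $\lceil N/(nq^d)\rceil$ copies, and keep $N$ columns. Stacking the real and imaginary parts replaces the Gram matrix by its real part and gives $\Psi$. ∎

### B. A Network for Linear Time

*Lemma 3:* There is an admissible $(3,g)$-network with $g=\lfloor\frac14\log_2\log N\rfloor$.

*Proof:* By Erdős and Sachs [15], there is a connected cubic graph $(V,E)$ of girth at least $g$ with $|V|\le2^{g+1}$. The girth forces $|V|\ge2^{g/2}$. Orient the edges and fix a rooted spanning tree. For $a\in V$, let $\pi_a\in\mathbb F_3^E$ be the signed indicator of the tree path from the root to $a$.

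There are $h=|V|/2+1$ edges $e_t=(a_t,b_t)$ outside the tree. For $u\in\{0,1\}^h$, put

$$z(u)=\sum_{t=1}^hu_t\,(\pi_{a_t}+\mathbf 1_{e_t}-\pi_{b_t})\in\mathbb F_3^E.$$

If $u\ne u'$, then $z(u)-z(u')$ is a non-zero circulation. Its support contains a cycle and so has at least $g$ edges. We identify vectors in $\mathbb F_3^E$ with diagonal matrices, so that rank is support size.

The inputs are $w_1,\dots,w_h$. For each $u$, compute $\sum_tu_tw_t$ at nodes with label zero and copy it to a node with label $z(u)$. From there, copy it along the spanning tree to nodes $(u,a)$ with labels $z(u)+\pi_a$. This takes size and length $O(h)$ for each $u$.

For each $t$ and each $u$ with $u_t=0$, let $u^+$ be $u$ with its $t$-th bit set. Create an output equal to node $(u^+,b_t)$ minus node $(u,a_t)$, and give it the label of $(u,a_t)$. Its value is $w_t$. The labels of its two predecessors differ only in the coordinate $e_t$, so it adds length one. Two outputs with the same $t$ have labels differing by $z(u)-z(u')$, of rank at least $g$.

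There are $n=h2^{h-1}$ outputs, and the size and length are $O(n)$. Since $c_0(\log N)^{1/8}\le h\le C(\log N)^{1/4}$ and $\nu=|E|<3h$, the network is admissible. ∎

### C. A Network with Larger Separation

In Lemma 3, $\log n$ is exponential in $g$. We now make it quasi-polynomial in $g$, using moment matrices as labels.

Let $\mathcal P_j$ be the space of functions $\{0,1\}^T\to\mathbb F_p$ of degree at most $j$. Write $\mathrm{ev}_\omega$ for evaluation at a point $\omega$. Put $\ell=\lceil\log_2g\rceil$ and $r=2\ell$. For a linear functional $z$ on $\mathcal P_{2r}$, let $Z(z)$ be the matrix of the form $(f,f')\mapsto z(ff')$ on $\mathcal P_r$. Note that $Z(\mathrm{ev}_\omega)$ has rank one. A *literal* is a coordinate $u_k$ or its complement $1-u_k$.

*Lemma 4:* Let $\Omega\subset\{0,1\}^T$ be the common zero set of some elements of $\mathcal P_2$. If $z$ is a linear combination of evaluations on $\Omega$ and $\operatorname{rank}Z(z)<g$, then $z$ is a combination of fewer than $g$ such evaluations.

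*Proof:* Rank zero implies $z=0$. It therefore suffices to show that a positive rank can be lowered by subtracting a multiple of one evaluation on $\Omega$.

For a product $\chi$ of $i$ literals, let $\rho(\chi)$ be the rank of $(f,f')\mapsto z(\chi ff')$ on $\mathcal P_{r-i}$. The subspaces $u_k\mathcal P_{r-i-1}$ and $(1-u_k)\mathcal P_{r-i-1}$ are orthogonal for this form. Hence

$$\rho(\chi u_k)+\rho(\chi(1-u_k))\le\rho(\chi).$$

Start with $\chi=1$. While some $k$ makes both terms positive, pass to the product with the smaller rank. The rank at least halves, so this stops after $i<\ell$ steps with $\rho(\chi)>0$. Put $j=r-i\ge\ell+1$.

For every $k$, one of its two literals, say $\bar u_k$, now satisfies $z(\chi\bar u_kf)=0$ for all $f\in\mathcal P_{2j-2}$. Let $\omega$ be the point where all $\bar u_k$ vanish, and put $\lambda=z(\chi)$. Expanding in the monomials $\bar u_I=\prod_{k\in I}\bar u_k$ gives

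$$z(\chi f)=\lambda f(\omega)\qquad\text{for all }f\in\mathcal P_{2j-1}\supset\mathcal P_r. \tag{6}$$

Suppose that $\lambda=0$. Since $\rho(\chi)>0$, we have $z(\chi\bar u_I)\ne0$ for some $I$ with $|I|=2j$. The $j$-subsets of $I$ then index a submatrix of the form with exactly one non-zero entry in each row and column. This gives $\rho(\chi)\ge\binom{2j}{j}>g$, a contradiction.

So $\lambda\ne0$. Applying (6) to the equations of $\Omega$ shows that $\omega\in\Omega$. Applying it to $f=\chi$ shows that $\chi(\omega)=1$. By (6) again, the kernel of $Z(z-\lambda\,\mathrm{ev}_\omega)$ contains both $\chi$ and the kernel of $Z(z)$. The latter does not contain $\chi$, so the rank has dropped. ∎

We also use the fact that evaluations at fewer than $2^\ell$ distinct points are linearly independent on $\mathcal P_\ell$. Indeed, in any such set, repeated halving isolates one point by a product of at most $\ell$ literals.

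*Lemma 5:* If $\log_2\log N+4\le g\le\exp(c_0\sqrt{\log\log N})$, there is an admissible $(p,g)$-network with $p=O(g^2)$.

*Proof: The graph.* Choose a prime $P\in[2^g,2^{g+1}]$ and an odd $k\in\{g,g+1\}$. Lazebnik and Ustimenko [16] construct a bipartite graph on two copies of $\mathbb F_P^k$ with girth at least $k+5$. Each vertex has exactly one neighbour with any prescribed first coordinate, computable in $O(k)$ field operations.

Left vertices $\theta$ are strings of $O(g^2)$ bits. Encode them with a binary linear code of length $4m=O(g^2)$ and distance at least $m$, which exists by the Gilbert–Varshamov bound. Let $d(\theta,\theta')$ be the Hamming distance between the encodings. Choose a prime $p\in(8m,16m)$, and keep only the right vertices whose first coordinate $t$ lies in $\{0,\dots,p-1\}$. Left degrees are now $p$, right degrees are $P$, and edges correspond to pairs $(\theta,t)$.

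A Boolean circuit with $g^{O(1)}$ NAND gates checks that $(\theta,t)$ is valid and computes both the encoding of $\theta$ and the right endpoint. Identify each edge with the vector of all input and gate values. The edges then form a set $\Omega\subset\{0,1\}^T$, with $T=g^{O(1)}$, defined by quadratic equations. In particular, $\dim\mathcal P_{2r}\le\exp(C\log^2g)$.

*The cover.* Form a graph on pairs consisting of a vertex and a functional $z$ on $\mathcal P_{2r}$. For each edge $e$ from $\theta$ to $b$, join $(\theta,z)$ to $(b,z+\mathrm{ev}_e)$. Keep one connected component, and call its $H$ right vertices *hubs*. We claim that distinct vertices $(\theta,z)$ and $(\theta,z')$ of this component satisfy

$$\operatorname{rank}Z(z-z')\ge g. \tag{7}$$

The functional $z-z'$ is an alternating sum of evaluations along a closed walk. It therefore annihilates every function in $\mathcal P_\ell$ that depends only on the bits of the left endpoint, and likewise for the right endpoint. If (7) failed, Lemma 4 would write $z-z'$ as a combination of fewer than $g$ edges with non-zero coefficients. By the independence noted above, these coefficients would sum to zero at every vertex. But these edges form a non-empty forest, which has a leaf. This proves (7).

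*The values.* The inputs are $w_{\theta,j}$, for all left vertices $\theta$ of the original graph and $0\le j<m$. Their number is $k_0=mP^k$. On an edge $e=(\theta',t)$, define

$$y_{\theta,j}(e)=t\,\big(j+d(\theta,\theta')\big)\pmod p.$$

Both factors are affine in the bits of $e$, so this is given by an element $y_{\theta,j}\in\mathcal P_2$. With $\zeta=e^{2\pi i/p}$, let the hub $(b,z)$ hold

$$\sum_{\theta,j}\zeta^{z(y_{\theta,j})}w_{\theta,j}.$$

The $t$-th neighbour of a left vertex $(\theta',z)$ then holds

$$\sum_{\theta,j}\zeta^{t(j+d(\theta,\theta'))}\,\zeta^{z(y_{\theta,j})}w_{\theta,j}. \tag{8}$$

For $\theta\ne\theta'$ we have $m\le j+d(\theta,\theta')<5m<p$. The first $m$ Fourier coefficients of (8), as a function of $t$, are therefore exactly $\zeta^{z(y_{\theta',j})}w_{\theta',j}$. One transform of length $p$ at each left vertex yields these $m\ge p/16$ outputs at cost $O(p\log p)$.

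*The network.* Compute all hub values once, at nodes with label zero, using $O(Hk_0)$ operations. Feed them into $k_0$ replicas of the component. In replica $i$, every node at a vertex $(\cdot,z)$ has label $Z(z)\oplus Q_i$. Here $Q_i$ is diagonal and lists the binary digits of $i$, each repeated $g$ times. Two outputs repeating the same input differ in rank by at least $g$, by (7) within a replica and by the blocks $Q_i$ between replicas.

The label dimension is $\nu\le\exp(C\log^2g)\le P$. Feeding a hub therefore has length at most $P$, and each of its $P$ outgoing wires has length one. The total length is at most $2k_0HP$ and the size is $O(k_0HP\log p)$. The number of outputs is $n=k_0HPm/p\ge k_0HP/16$.

Finally, $n/k_0\ge2^{g-4}\ge\log N$. Since $H\le P^kp^{\dim\mathcal P_{2r}}$, we also have $\log n\le\exp(C\log^2g)$. The network is admissible if $c_0$ is small enough. ∎

### D. Derivation of the Operation Count

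*Proof of Theorem 1:* Lemmas 2 and 3 give $\Psi$ at the first cost in (1), which is $O(N)$ if $M\le\log N$. For $M>\log N$, Lemmas 2 and 5 give $\Psi$ at the second cost, on taking

$$g=\min\big\{\lceil\log_2M\rceil+4,\ \lfloor\exp(c_0\sqrt{\log\log N})\rfloor\big\}.$$

We use the cheaper of the two. By Gershgorin's theorem, $\Psi$ has $\delta_k\le k/M$. Fact 1 therefore makes $\Psi$, with random column signs, an $(\epsilon/7,\eta/3)$-embedding into dimension $O(N/\log N)$.

Pad this dimension to a power of two. Facts 1 and 2 give a second such embedding, into dimension $O(M\log^4N)$, at cost $O(N)$. Fact 3 gives a third, into dimension $M$, at cost $O(M^2\log^4N)=O_\gamma(N)$. With independent randomness, their product is an $(\epsilon,\eta)$-embedding.

The only coefficients that may be large are the rescaling in Fact 2 and the $O(p)$ multipliers, of modulus $O(p)$, in Bluestein's algorithm for a transform of length $p$. Splitting each into logarithmically many bounded factors does not change the order of the cost. ∎

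*Proof of Corollary 1:* For each support of size $s$, take a $1/4$-net of its unit sphere with at most $9^s$ points. Distortion at most $\delta/2$ on all these nets implies $\delta_s\le\delta$. Apply Theorem 1 with $\epsilon=\delta/2$ and $\eta=(9eN/s)^{-2s}$, and take a union bound. ∎

## V. The Price of Speed

The circuits of Section IV subtract nearly equal quantities. We now show that some loss of accuracy is unavoidable, whatever the size of the coefficients. In the notation of (4), put

$$\kappa_{vw}=\|a_v\|_2\,|W_{wv}|\,\|b_w\|_2,\qquad\mathcal E=\frac1N\sum_{v\to w}\kappa_{vw}^2.$$

Suppose that the input has covariance $I/N$ and that each wire suffers an independent centred relative error of variance $\sigma^2$. To leading order, the mean squared output error is then $\sigma^2\mathcal E$.

*Theorem 3:* If $M\le N/2$ and $\delta_s\le1/5$, every circuit for $\Phi$ satisfies

$$\mathcal L\,\mathcal E\ge N\lfloor\log_5s\rfloor^2/60.$$

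In particular, a circuit with $\mathcal E=O(\log s)$ has size $\Omega(N\log s)$. A subsampled Hadamard matrix, applied by the usual butterflies, has $\mathcal L=O(N\log N)$ and $\mathcal E=O(\log N)$. The theorem is therefore sharp up to a constant for $s=N^\alpha$ with $0<\alpha<1$ fixed.

*Proof:* For each input $i$, define $f_i(v,w)=(\Phi_i^*b_w)W_{wv}A_{vi}$. Since $A=J+WA$ and $B=O+BW$, both the inflow and the outflow at an internal node $v$ equal $(\Phi_i^*b_v)A_{vi}$. So $f_i$ is a complex flow with a single source $\|\Phi_i\|_2^2$ at $i$ and a sink $|\Phi_{ji}|^2$ at each output $j$.

Put $\rho=\lfloor\log_5s\rfloor$ and $\varphi_i(v)=\max\{\rho-\operatorname{dist}(i,v),0\}$. At most $s$ inputs lie within distance $\rho$ of any node. Summation by parts gives

$$\sum_i\sum_{v\to w}f_i(v,w)\big(\varphi_i(v)-\varphi_i(w)\big)=\rho\|\Phi\|_F^2-\sum_{i,j}\varphi_i(j)|\Phi_{ji}|^2\ge\rho\Big(\frac{4N}5-\frac{6M}5\Big)\ge\frac{\rho N}5.$$

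For a fixed wire, only the set $\Gamma$ of inputs within distance $\rho$ of $w$ contributes, and $|\varphi_i(v)-\varphi_i(w)|\le1$. The contribution of that wire is thus at most $\|a_v\|_2|W_{wv}|\|\Phi_\Gamma^*b_w\|_2\le\sqrt{6/5}\,\kappa_{vw}$ in modulus. There are at most $2\mathcal L$ wires, so the Cauchy–Schwarz inequality gives $\rho^2N^2/30\le2\mathcal LN\mathcal E$. ∎

## VI. Comparison to Earlier Work

Theorem 1 has the same range and number of rows as the $O(N\log M)$ transform of [6]. Linear time was known in two special situations. The mailman algorithm [17] applies a sign matrix in $O(N+NM/\log N)$ operations. For a restricted isometry with $M\approx s\log N$, this is linear only for bounded $s$. Lean Walsh transforms [18] run in linear time, but only preserve the norms of sufficiently spread vectors.

Several ideas in Section IV come from elsewhere. Braverman and He [19] used locally decodable codes to show that coding can beat routing in undirected multicast networks, and our networks exploit the same effect. The graph behind Lemma 3 is modelled on the homology covers of [20]. The decoding rule (8) is of matching-vector type [21], and Lemma 4 is related to the decomposition of low-rank moment matrices in [22].

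As we recall it, conjugating a network code by commuting unitary operators also underlies an exact Fourier algorithm announced by OpenAI in 2026, which saves a very small power of $\log N$. We have not consulted that work and use no result from it. Such a saving would exceed ours when $M$ is a power of $N$. It would not give the bounds $O(N)$ and $O(N\log\log M)$.

Ailon's lower bounds are $\Omega(N\log N)$ for in-place computations with unitary gates [11], and $\Omega(N\log N/R)$ when every intermediate map has condition number at most $R$ [12]. Corollary 2 is quantitatively weaker, but it allows any amount of memory, any conditioning and constant error. To our knowledge it is the first superlinear bound for the unitary transform that assumes only bounded coefficients. Lemma 1 is a form of Morgenstern's estimate, and the passage from determinants to local approximation is in the spirit of Lück's theorem [23]. Theorem 3 is a counterpart of Ailon's trade-off for general circuits and all aspect ratios $N/M\ge2$.

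## VII. What the Theorems Leave Open

The question in the title is settled here only at the two ends of the range. We do not know whether linear time is possible for $s=N^\alpha$. In the proportional regime the bound $N\log\log N$ need not be sharp, and we prove no superlinear size bound for unrestricted coefficients.

Theorem 1 is an asymptotic statement about exact arithmetic. It does not count the one-off cost of building the circuit, and its savings appear only for very large $N$. We do not propose it as a practical replacement for the fast Fourier transform. Indeed, Theorem 3 shows that any circuit of size $o(N\log s)$ must amplify rounding errors by more than order $\log s$.

## VIII. Conclusion

We can now say the following about the cost of the operators used in iterative recovery.

- *Linear time.* For polylogarithmic sparsity, the optimal number of observations is compatible with $O(N)$ operations per iteration.
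- *Larger sparsity.* The cost is $O(N\log\log M)$ as long as $\log M\le\exp(c_0\sqrt{\log\log N})$.
- *Proportional sparsity.* With bounded coefficients, $\Omega(N\log\log N)$ operations are necessary.
- *The Fourier transform.* The same bound holds for the unitary transform and for every matrix within distance $1/2$ of it.
- *Accuracy.* For sparsity a power of $N$, subsampled Hadamard matrices minimise the product of operation count and rounding amplification, up to a constant.
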